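\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\EOL}{\textup{\textsc{End-of-Line}}}

\numberwithin{equation}{section}

\begin{document}
\title{On integer factoring and Nash equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that integer factoring has a randomized polynomial-time reduction to the class $\PPAD$. Consequently, finding a Nash equilibrium of a two-player game is at least as hard as factoring. This answers a question of Je\v{r}\'abek, who obtained such reductions to the classes $\mathsf{PPA}$ and $\mathsf{PPP}$, both of which contain $\PPAD$.
\end{abstract}

\maketitle

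\section{Introduction}

Every finite game has a Nash equilibrium, but no efficient way of finding one is known. To describe the difficulty of this task, Papadimitriou \cite{Pap} introduced the class $\PPAD$ of search problems that reduce in polynomial time to the following problem, called \EOL. We are given Boolean circuits $S,P:\{0,1\}^\ell\to\{0,1\}^\ell$ with $P(0^\ell)=0^\ell\neq S(0^\ell)$, and we must find a string $v$ such that
\begin{equation}\label{eol}
P(S(v))\neq v,\qquad\text{or}\qquad v\neq 0^\ell\ \text{ and }\ S(P(v))\neq v.
\end{equation}
In other words, we know the start of one path in a union of directed paths and cycles, and we look for any other endpoint. By the work of Daskalakis--Goldberg--Papadimitriou \cite{DGP} and Chen--Deng--Teng \cite{CDT}, finding a Nash equilibrium is $\PPAD$-complete, already for two players.

Since \EOL{} always has a solution, one does not expect it to be $\mathsf{NP}$-hard, and evidence for its difficulty has been sought in cryptography. Bitansky--Paneth--Rosen \cite{BPR} derived its hardness from indistinguishability obfuscation and one-way functions. Later results assume the hardness of iterated squaring in the random oracle model \cite{CHK,EFKP}, the subexponential hardness of learning with errors \cite{JKKZ}, or the polynomial hardness of both learning with errors and iterated squaring \cite{BCH}; see \cite{BFHS} for more recent references. Iterated squaring is easy once the modulus has been factored, but no converse is known. Is the hardness of factoring enough by itself?

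The closest results concern the classes $\mathsf{PPA}$ and $\mathsf{PPP}$ of \cite{Pap}, which contain $\PPAD$ and correspond to the undirected parity argument and to the pigeonhole principle. Buresh-Oppenheim \cite{BO} reduced the factoring of certain special integers to these classes. Je\v{r}\'abek \cite{Jer} gave randomized reductions to both classes for all integers, and derandomized them under the generalized Riemann Hypothesis. He then asked whether factoring has some form of reduction to $\PPAD$ \cite[Problem 5.2]{Jer}.

We show that it does. By a proper divisor of $N$ we mean a divisor $d$ with $1<d<N$.

\begin{theorem}\label{main}
There are a probabilistic polynomial-time algorithm $\mathcal R$ and a deterministic polynomial-time algorithm $\mathcal D$ with the following property. Given any composite integer $N$ with $n$ bits, $\mathcal R$ outputs an instance of \EOL. With probability at least $1-2^{-n}$, the algorithm $\mathcal D$, given $N$ and the coins of $\mathcal R$, turns every solution of this instance into a proper divisor of $N$.
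\end{theorem}

No unproved hypothesis is used. By \cite{CDT}, one may replace the instance by a two-player game and its solutions by Nash equilibria. Hence a polynomial-time algorithm for Nash equilibria would factor all integers in expected polynomial time. Likewise, if some efficiently samplable distribution of composite integers is hard to split on average, then some efficiently samplable distribution of games is hard to solve on average. By the union bound, a single string of coins works for all composite $n$-bit integers, so the reduction can be made deterministic with polynomial advice. We do not know how to remove the advice.

The proof starts, as in \cite{Jer}, from units $a,b$ modulo $N$ such that none of $a$, $b$, $ab$ is a square. This cannot happen in a finite field. We give two proofs of that fact which can be followed step by step in $\Z/N\Z$, and in which every failing step exposes a divisor of $N$. The first one counts the points of the projective plane along a pencil of conics. It is effective because conics modulo $N$ can be solved without factoring $N$, as Pollard and Schnorr \cite{PS} discovered. This produces a directed graph with $N$ known sources, far too many for the known reduction from several sources to one \cite{GH}. The second proof is a partial fraction computation in the style of Eisenstein, and it produces a flow with a single known source which is conserved only modulo $N$. We then use copies of the first graph to absorb the errors of this flow.

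Section~\ref{sec:lemmas} sets up a calculus of flows and relates it to \EOL. The count along conics is carried out in Section~\ref{sec:integers}, and the computation modulo $N$ in Section~\ref{sec:modN}. In Section~\ref{sec:proof} we combine the two and deduce Theorem~\ref{main}. Appendix~\ref{sec:appendix} contains two elementary algorithms used along the way.

\section{Lemmas related to flows and End-of-Line}\label{sec:lemmas}

Let $N\geq 3$ be an odd integer with $n$ bits, and let $R=\Z/N\Z$. Any nonzero element of $R$ that is not a unit gives a proper divisor of $N$ by Euclid's algorithm. The following result was proved by Pollard--Schnorr \cite{PS} under the generalized Riemann Hypothesis, and by Adleman--Estes--McCurley \cite{AEM} unconditionally.

\begin{lemma}\label{conic}
There is a probabilistic polynomial-time algorithm which, given an odd integer $N$ and $t,m\in R^\times$, finds with probability at least $1/2$ a pair $(u,v)\in R^2$ such that $u^2-tv^2=m$.
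\end{lemma}

A \emph{seed} is a quadruple $(N,a,b,\rho)$, where $a,b\in R^\times$ and $\rho$ is a string of coins for $2n+5$ runs of this algorithm. We call it \emph{admissible} if
\begin{enumerate}
\item[(A1)] none of $a$, $b$, $ab$ is a square in $R$;
\item[(A2)] for all $t,m\in R^\times$, at least one of the runs with coins $\rho$ solves $u^2-tv^2=m$.
\end{enumerate}
By Lemma~\ref{seeds}, such seeds can be sampled in all cases that concern us.

All objects below depend on an admissible seed. We call a constant or a function \emph{efficient} if a fixed deterministic algorithm computes it from the seed, and from the argument if there is one, in time polynomial in $n$. A permutation is efficient if both it and its inverse are.

A \emph{box} is a set $\{0,1,\dots,L-1\}$, where $L\geq1$ is efficient and written in binary. We identify $R$, and products of boxes, with boxes in the usual way. On any box, $\delta$ denotes the indicator function of the point $0$. We write $(f\otimes h)(x,y)=f(x)h(y)$, so that $\delta\otimes\delta=\delta$.

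Let $\Lambda$ be one of the rings $\Z$, $R$ and
$$
A=R[\alpha,\beta]/(\alpha^2-a,\ \beta^2-b),
$$
and let $X$ be a box. An efficient function $e:X\to\Lambda$ is \emph{revealing} if a proper divisor of $N$ can be computed efficiently from any $x$ with $e(x)\neq0$. A function $f:X\to\Lambda$ is \emph{null over $\Lambda$} if
\begin{equation}\label{null}
f=\sum_{i=1}^r\big(g_i-g_i\circ\sigma_i\big)+e,
\end{equation}
where $r$ is bounded by an absolute constant, the $g_i:X\to\Lambda$ are efficient functions, the $\sigma_i$ are efficient permutations of $X$, and $e$ is revealing. If $\delta$ is null, then summing \eqref{null} over $X$ shows that $e$ does not vanish identically. Our aim is to prove that $\delta$ is null over $\Z$.

\begin{lemma}\label{closure}
The following statements hold over each of the rings $\Lambda$.
\begin{enumerate}
\item A linear combination of two null functions on $X$, with efficient constant coefficients, is null.
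\item If $f$ is null on $X$ and $h$ is an efficient function on a box $Y$, then $f\otimes h$ and $h\otimes f$ are null.
\item The extension by zero of a null function to a larger box is null.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), note that a linear combination of two revealing functions can be nonzero only where one of them is. For (2), replace $g_i$, $\sigma_i$ and $e$ in \eqref{null} by $g_i\otimes h$, $\sigma_i\times\mathrm{id}$ and $e\otimes h$, and argue symmetrically for $h\otimes f$. For (3), extend $g_i$ and $e$ by zero and $\sigma_i$ by the identity.
\end{proof}

The next lemma is a version, with multiplicities written in binary, of the reduction from finding an unbalanced vertex to \EOL{} (see \cite{BCEIP,GH}). The general connection between $\PPAD$ and identities with integer coefficients is developed in \cite{GHJ}.

\begin{lemma}\label{flow}
Suppose that $\delta$ is null over $\Z$ on some box. Then one can efficiently construct an instance of \EOL{} such that a proper divisor of $N$ can be computed efficiently from any of its solutions.
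\end{lemma}
\begin{proof}
Write $\delta$ in the form \eqref{null} on the box $X$. If $e(0)\neq0$ we already have a divisor, and any instance will do. Assume that $e(0)=0$.

We define a directed multigraph on $X$, with loops allowed. For each $i$, each $x\in X$ and each $1\leq j\leq|g_i(x)|$ there is an arc labelled $(i,x,j)$. It goes from $x$ to $\sigma_i^{-1}(x)$ if $g_i(x)>0$, and in the opposite direction if $g_i(x)<0$. We add one more arc, which enters the vertex $0$ and has no tail. The number of arcs entering a vertex $x$, minus the number leaving it, is then
\begin{equation}\label{balance}
\delta(x)-\sum_{i=1}^r\big(g_i(x)-g_i(\sigma_i(x))\big)=e(x).
\end{equation}

The values $g_i(x)$ have polynomially many bits. Hence we can encode the arcs by strings of a common polynomial length $\ell$, with $0^\ell$ encoding the added arc. At each vertex $x$, list the entering arcs and the leaving arcs in the lexicographic order of their labels, with the added arc last. The other arcs at $x$ come in at most $2r$ blocks, labelled $(i,x,\cdot)$ and $(i,\sigma_i(x),\cdot)$, whose sizes we can compute. So we can pass efficiently from an arc to its position in either list, and back.

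Whenever a vertex has both a $k$-th entering arc $v$ and a $k$-th leaving arc $w$, put $S(v)=w$ and $P(w)=v$. Let $S$ and $P$ fix every string on which they have not yet been defined. These maps are efficient, so we can construct circuits for them. We have $P(0^\ell)=0^\ell$, and $S(0^\ell)\neq0^\ell$ because $e(0)=0$.

A string that encodes no arc does not satisfy \eqref{eol}. If an arc $v$ enters a vertex $x$ with $e(x)=0$, then $P(S(v))=v$ by \eqref{balance}. If it leaves such a vertex, then $S(P(v))=v$. Thus every solution is an arc with an endpoint $x$ such that $e(x)\neq0$, and this endpoint gives a divisor.
\end{proof}

A \emph{near-bijection} between boxes $X$ and $Y$ is a pair of mutually inverse partial maps, $\phi$ from $X$ to $Y$ and $\psi$ from $Y$ to $X$. We require efficient algorithms which return the value of each map where it is defined, and a proper divisor of $N$ where it is not.

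\begin{lemma}\label{bijection}
Suppose that there is a near-bijection between boxes of sizes $L,L'\geq2$. Then the functions
$$
(L-L')\,\delta\qquad\text{and}\qquad\left(\binom L2-\binom{L'}2\right)\delta
$$
are null over $\Z$ on a common box.
\end{lemma}
\begin{proof}
Place $X$ and $Y$ one after the other in a box of size $L+L'$. Let $\sigma$ exchange $x$ and $\phi(x)$ whenever the latter is defined, and fix all other points. Then $1_X-1_Y$ agrees with $1_X-1_X\circ\sigma$ except where $\phi$ or $\psi$ is undefined, so it is null.

The function $f=1_X-1_Y-(L-L')\delta$ has total sum zero, and its partial sums $g(x)=\sum_{y\leq x}f(y)$ are efficient. Hence $f=g-g\circ\tau$, where $\tau(x)=x-1$ modulo $L+L'$. Subtracting, we see that $(L-L')\delta$ is null.

For the second function we pass to subsets, a device also used in \cite{BR,GH}. The map $\{x,x'\}\mapsto\binom{x'}2+x$, where $x<x'$, identifies the two-element subsets of $X$ with a box of size $\binom L2$, efficiently in both directions. The same applies to $Y$. Applying $\phi$ or $\psi$ to both elements of a subset gives a near-bijection between these two boxes. We conclude by the first part and Lemma~\ref{closure}~(3).
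\end{proof}

\section{An identity over the integers}\label{sec:integers}

Consider the conics through the four points $(\pm\sqrt a:\pm\sqrt b:1)$. If $R$ were a field satisfying (A1), each of the $N^2+N+1$ points of the projective plane would lie on exactly one of them. The three singular conics would have one point each, and the other $N-2$ would have $N+1$ points each. These two counts differ by $2N$. We turn this discrepancy into the following statement.

\begin{theorem}\label{overZ}
For admissible seeds, the function $N\delta$ is null over $\Z$ on some box.
\end{theorem}
\begin{proof}
Let $\PP^d$ be the set of nonzero vectors in $R^{d+1}$ whose first nonzero coordinate is $1$. It has $1+N+\dots+N^d$ elements. Given a nonzero vector $\mathbf w$, let $[\mathbf w]\in\PP^d$ be the result of dividing it by its first nonzero coordinate. If this coordinate is not a unit, the computation \emph{aborts}, by which we always mean that it stops with a proper divisor of $N$. Note that $[\lambda\x]=\x$ for $\x\in\PP^d$ and $\lambda\in R^\times$. Put
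$$
X=\PP^2\setminus\{(1,0,0),(0,1,0),(0,0,1)\},\qquad Y=\big(R\setminus\{0,a/b\}\big)\times\PP^1.
$$
The lexicographic order identifies these sets, efficiently in both directions, with boxes of sizes
\begin{equation}\label{sizes}
L=N^2+N-2\qquad\text{and}\qquad L'=(N-2)(N+1)=N^2-N-2.
\end{equation}
We shall construct a near-bijection between them.

For $\x=(x,y,z)$ and $t\in R$, write $m_t=a-tb$ and
$$
F=x^2-az^2,\qquad G=y^2-bz^2,\qquad Q_t(\x)=F-tG=x^2-ty^2-m_tz^2.
$$
Suppose that $t$ and $m_t$ are units. Let $(u,v)$ be the first solution of $u^2-tv^2=m_t$ found with the coins $\rho$. It exists by (A2), and it depends only on $t$ and the seed. Define a linear map $W_t:\x\mapsto(w_0,w_1,w_2)$ by
$$
w_0=ux-tvy+m_tz,\qquad w_1=uy-vx,\qquad w_2=t^{-1}(ux-tvy-m_tz).
$$
Its determinant is $\pm2m_t^2/t$, which is a unit. Since $(ux-tvy)^2-t(uy-vx)^2=m_t(x^2-ty^2)$, we have
\begin{equation}\label{split}
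t\,(w_0w_2-w_1^2)=m_t\,Q_t(\x).
\end{equation}
The map $\nu(s_0,s_1)=(s_0^2,s_0s_1,s_1^2)$ is a bijection from $\PP^1$ onto $\{\mathbf w\in\PP^2:w_0w_2=w_1^2\}$. Indeed, a point of this set with $w_0=1$ equals $(1,w_1,w_1^2)$. If $w_0=0$, then $w_1\in\{0,1\}$ and $w_1^2=0$, so the point is $(0,0,1)$.

We now describe a procedure $\phi_0$ on $X$. Given $\x\in X$, it aborts if some coordinate is a nonzero non-unit. Otherwise at least two coordinates are units, and the remaining one is a unit or zero. In this case the three elements
$$
F,\qquad G,\qquad H=aG-bF=ay^2-bx^2
$$
are nonzero. For if $z=0$, then $F$ and $G$ are units, while if $z$ is a unit, the vanishing of $F$ or $G$ would make $a$ or $b$ a square. Similarly, $H$ is a unit if $y=0$, while if $y$ is a unit, $H=0$ would give $ab=(bx/y)^2$. Thus we can abort unless $F$, $G$ and $H$ are all units. If they are, put $t=F/G$. Both $t$ and $m_t=H/G$ are units, so $t\notin\{0,a/b\}$, and $Q_t(\x)=0$. By \eqref{split} we may set
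$$
\phi_0(\x)=\big(t,\ \nu^{-1}([W_t\x])\big)\in Y,
$$
unless the normalization aborts.

Next we describe a procedure $\psi_0$ on $Y$. For $(t,\mathbf s)\in Y$, the elements $t$ and $m_t$ are nonzero, so we can abort unless both are units. If they are, set
$$
\psi_0(t,\mathbf s)=[W_t^{-1}\nu(\mathbf s)],
$$
again unless the normalization aborts. By \eqref{split}, this point is a zero of $Q_t$. It lies in $X$, since $Q_t$ takes the unit values $1$, $-t$, $-m_t$ at the three excluded points.

If $\phi_0(\x)=(t,\mathbf s)$, then $W_t^{-1}\nu(\mathbf s)$ is a unit multiple of $\x$, so $\psi_0(t,\mathbf s)=\x$. Conversely, suppose that $\psi_0(t,\mathbf s)=\x$ and that $\phi_0$ does not abort on $\x$. Then $G$ is a unit and $F=tG$, so $\phi_0$ recovers the same $t$. As $W_t\x$ is a unit multiple of $\nu(\mathbf s)$, we get $\phi_0(\x)=(t,\mathbf s)$. Let $\phi=\phi_0$, and let $\psi$ be the restriction of $\psi_0$ to the points where the composite $\phi_0\circ\psi_0$ does not abort. Then $(\phi,\psi)$ is a near-bijection.

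Finally, by \eqref{sizes},
$$
L-L'=2N,\qquad\binom L2-\binom{L'}2=\frac{(L-L')(L+L'-1)}2=N(2N^2-5).
$$
Since $N=N(2N^2-5)-(N^2-3)\cdot2N$, the theorem follows from Lemmas~\ref{bijection} and~\ref{closure}.
\end{proof}

\section{An identity modulo $N$}\label{sec:modN}

To apply Lemma~\ref{flow} we must remove the factor $N$ from Theorem~\ref{overZ}. The complementary result that we need is the following.

\begin{theorem}\label{overR}
For admissible seeds, the function $\delta$ is null over $R$ on some box.
\end{theorem}

We first indicate the idea. For a prime $p$ and an element $\xi\notin\mathbb F_p$ of an extension field, we have
$$
\sum_{u\in\mathbb F_p}\frac1{u+\xi}=\frac1{\xi-\xi^p},
$$
so these sums determine the Frobenius map. By rearranging terms, one can show that the map so determined is additive and commutes with inversion. In the ring $A$ it would have to change the sign of each of $\alpha$, $\beta$ and $\alpha\beta$, and these requirements are incompatible. The rearrangement that gives additivity is the one used by Eisenstein to obtain the addition formula for the cotangent (see \cite[Chapter II]{Weil}).

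\subsection{Proof of Theorem \ref{overR}: first step}
We work over $A$, on boxes $R^d$ with $d$ bounded by an absolute constant. A function $f$ on $R^j$ is also regarded as the function $f\otimes\delta$ on $R^d$ for $d>j$. For efficient functions $f$ and $g$, write $f\sim g$ if $f-g$ is null on some such $R^d$. By Lemma~\ref{closure}, we may always increase $d$, and $\sim$ is an equivalence relation that respects sums and multiplication by efficient constants. We shall use these rules a bounded number of times. By definition, $f\sim f\circ\sigma$ for any efficient permutation $\sigma$, and $f\sim g$ whenever $f-g$ is revealing. Applying Lemma~\ref{closure}~(2) to $f\otimes(g-c\delta)$, we also see that
\begin{equation}\label{fubini}
g\sim c\,\delta\quad\Longrightarrow\quad f\otimes g\sim c\,f.
\end{equation}

The algorithm of Lemma~\ref{inverse} either inverts a given nonzero element of $A$, or returns a proper divisor of $N$. In this section we divide by a bounded number of nonzero constants, which depend only on the seed. If the algorithm returns a divisor for one of them, then Theorem~\ref{overR} holds for that seed with $e=\delta$ in \eqref{null}. We may therefore assume that all these constants are invertible.

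For an efficient constant $\xi\in A\setminus R$, define $E_\xi:R\to A$ by
$$
E_\xi(u)=\frac1{u+\xi},
$$
with the convention that $E_\xi(u)=0$ if the algorithm returns a divisor on the input $u+\xi$.

\begin{lemma}\label{reciprocal}
Let $\xi,\eta\in A\setminus R$ be efficient constants with $\xi\eta\in R^\times$. Then $\xi E_\xi+\eta E_\eta\sim\delta$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the involution of $R$ that sends each unit $u$ to $\xi\eta/u$ and fixes all other elements. Then $\xi E_\xi+\eta E_\eta\sim h$, where $h(u)=\xi E_\xi(u)+\eta E_\eta(\sigma(u))$. Suppose that neither of the two inversions in $h(u)$ returns a divisor. If $u=0$, then $h(u)=2$. If $u$ is a unit, then
$$
h(u)=\frac{\xi}{u+\xi}+\frac{\eta}{\xi\eta/u+\eta}=\frac\xi{u+\xi}+\frac u{\xi+u}=1.
$$
Any other $u$ gives a divisor. Hence $h-1-\delta$ is revealing. The constant function $1$ on $R$ is null over $A$, because it equals $g(u)-g(u-1)$ for the function $g(u)=u$. Thus $h\sim\delta$.
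\end{proof}

We call an element of $A$ \emph{pure} if it is a nonzero $R$-linear combination of $\alpha$, $\beta$ and $\alpha\beta$.

\begin{lemma}\label{pure}
If $\xi$ is a pure efficient constant, then $E_\xi\sim(2\xi)^{-1}\delta$.
\end{lemma}
\begin{proof}
Suppose first that $\xi$ is one of $c\alpha$, $c\beta$, $c\alpha\beta$, where $c\in R$ is nonzero. By our convention $c$ is a unit, so $\xi^2\in R^\times$. The claim is then Lemma~\ref{reciprocal} with $\eta=\xi$.

Every pure element is a sum of at most three such terms, and the partial sums are pure. So it suffices to deduce the claim for $\xi+\eta$ from the claims for $\xi$ and $\eta$, when all three are pure. We use the identity
$$
\frac1{UV}=\frac1{(U+V)U}+\frac1{(U+V)V}
$$
with $U=u+\xi$ and $V=v+\eta$. It shows that
$$
E_\xi(u)E_\eta(v)=E_{\xi+\eta}(u+v)E_\xi(u)+E_{\xi+\eta}(u+v)E_\eta(v)
$$
for every $(u,v)\in R^2$ at which none of the three inversions returns a divisor. The maps $(u,v)\mapsto(u+v,u)$ and $(u,v)\mapsto(u+v,v)$ are efficient permutations of $R^2$. Therefore
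$$
E_\xi\otimes E_\eta\sim E_{\xi+\eta}\otimes E_\xi+E_{\xi+\eta}\otimes E_\eta.
$$
By \eqref{fubini} and the claims for $\xi$ and $\eta$, this becomes
$$
\frac1{4\xi\eta}\,\delta\sim\left(\frac1{2\xi}+\frac1{2\eta}\right)E_{\xi+\eta}=\frac{\xi+\eta}{2\xi\eta}\,E_{\xi+\eta}.
$$
Multiplying by $2\xi\eta/(\xi+\eta)$ gives the result.
\end{proof}

\subsection{The element $\alpha+\beta+\alpha\beta$}
Let $\xi=\alpha+\beta+\alpha\beta$, and write
$$
\xi^{-1}=s+\eta,\qquad\eta=x\alpha+y\beta+z\alpha\beta,\qquad s,x,y,z\in R.
$$
Comparing the coefficients of $1$, $\alpha$, $\beta$ and $\alpha\beta$ in $\xi\xi^{-1}=1$, we get
$$
ax+by+abz=1,\qquad s+b(y+z)=0,\qquad s+a(x+z)=0,\qquad s+x+y=0.
$$
The first equation shows that $\eta$ is pure. If $s=0$, the other three give $y+z=x+z=x+y=0$. As $N$ is odd, this forces $x=y=z=0$, which is impossible. Hence $s\neq0$.

The function $E_{s+\eta}$ is a translate of $E_\eta$, so $E_{s+\eta}\sim E_\eta$. Applying Lemma~\ref{reciprocal} to $\xi$ and $s+\eta$, and then Lemma~\ref{pure} to $\xi$ and $\eta$, we obtain
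$$
\delta\sim\xi E_\xi+(s+\eta)E_{s+\eta}\sim\left(\frac12+\frac{s+\eta}{2\eta}\right)\delta=\delta+\frac s{2\eta}\,\delta.
$$
Subtracting $\delta$ and multiplying by $2\eta/s$, we conclude that $\delta$ is null over $A$ on some box $R^d$. Now take the coefficient of $1$ in each term of the corresponding identity \eqref{null}. This does not enlarge the support of $e$, so $\delta$ is null over $R$. The proof of Theorem~\ref{overR} is complete.\qed

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Consider first an admissible seed. By Theorem~\ref{overR}, we have an identity \eqref{null} for $\delta$ over $R$ on a box $X$. Lift the values of the $g_i$ and of $e$ to $\{0,\dots,N-1\}$. The lift of $e$ has the same support as $e$, so it is revealing. The function
$$
h=\frac1N\Big(\delta-\sum_{i=1}^r(g_i-g_i\circ\sigma_i)-e\Big)
$$
is efficient and takes integer values, and $\delta-Nh$ is null over $\Z$ on $X$. By Theorem~\ref{overZ}, the function $N\delta$ is null over $\Z$ on a box $Y$. On $X\times Y$ we have
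$$
\delta\otimes\delta=(\delta-Nh)\otimes\delta+h\otimes(N\delta),
$$
and both terms on the right are null by Lemma~\ref{closure}. Thus $\delta$ is null over $\Z$. Lemma~\ref{flow} now gives a polynomial-time construction which turns an admissible seed into an instance of \EOL{} all of whose solutions yield a proper divisor of $N$.

We extend this construction to arbitrary seeds by imposing its polynomial time bounds on all the algorithms involved. If the result is not a pair of circuits with $P(0^\ell)=0^\ell\neq S(0^\ell)$, we replace it by a fixed instance. In particular, we never need to test admissibility.

Let $N$ be composite. If $N$ is even or a perfect power, a proper divisor can be found in deterministic polynomial time, and $\mathcal R$ outputs a fixed instance. Otherwise $N$ is odd and has two distinct prime factors. In this case $\mathcal R$ runs the algorithm of Lemma~\ref{seeds} independently $2n$ times, and constructs an instance from each seed obtained. With probability at least $1-(2/3)^{2n}>1-2^{-n}$, some run produces a proper divisor or an admissible seed.

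It remains to merge the instances. Buss and Johnson \cite{BJ} proved that a total $\mathsf{NP}$ search problem with a polynomial-time Turing reduction to \EOL{} also has a many-one reduction to it. We apply this to the problem of solving every instance in a given list. Thus $\mathcal R$ can output a single instance, from any solution of which $\mathcal D$ recovers solutions of all the instances constructed above. The algorithm $\mathcal D$ decodes each of them as in Lemma~\ref{flow}, and adds any divisors found directly by $\mathcal R$. It returns the first of these candidates that is a proper divisor of $N$. This proves the theorem.\qed

\appendix
\section{Some computations modulo $N$}\label{sec:appendix}

\begin{lemma}\label{inverse}
Assume \textup{(A1)}. Given a nonzero $\xi\in A$, one can efficiently compute either the inverse of $\xi$ or a proper divisor of $N$.
\end{lemma}
\begin{proof}
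Suppose first that $\xi=x+y\alpha$ with $x,y\in R$. We have a divisor unless each of $x$ and $y$ is zero or a unit. In that case, since they are not both zero and $a$ is not a square, $x^2-ay^2\neq0$. Either this element gives a divisor, or it is a unit and $\xi^{-1}=(x-y\alpha)/(x^2-ay^2)$.

In general, write $\xi=\zeta_0+\zeta_1\beta$ with $\zeta_0,\zeta_1\in R[\alpha]$. By the first case we may assume that $\zeta_1\neq0$ and that we have found its inverse. It is then enough to invert $\zeta+\beta$, where $\zeta=\zeta_0/\zeta_1$. We have $(\zeta+\beta)(\zeta-\beta)=\zeta^2-b\in R[\alpha]$, and the first case applies again if $\zeta^2\neq b$.

Suppose finally that $\zeta^2=b$, and write $\zeta=x+y\alpha$. Then $2xy=0$ and $x^2+ay^2=b$. If $y=0$, then $b=x^2$, and if $x=0$, then $ab=(ay)^2$. Both are excluded by (A1). As $N$ is odd, $x$ is a nonzero zero divisor, and it gives a proper divisor of $N$.
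\end{proof}

\begin{lemma}\label{seeds}
There is a probabilistic polynomial-time algorithm which, given an odd integer $N$ with at least two distinct prime factors, outputs with probability greater than $1/3$ either a proper divisor of $N$ or an admissible seed.
\end{lemma}
\begin{proof}
A uniformly random integer in $[0,2^n)$ lies in $[1,N-1]$ with probability at least $1/2$. Allowing six attempts for each of $a$ and $b$, we obtain two independent uniform elements of $[1,N-1]$ with probability at least $31/32$. If one of them is not a unit, we have a divisor. Conditional on both being units, they are independent and uniform in $R^\times$.

Let $p\neq q$ be primes dividing $N$. The Legendre symbols modulo $p$ and $q$ define a surjective homomorphism $R^\times\to\{\pm1\}^2$. The images of $a$ and $b$ are distinct and nontrivial with probability $\frac34\cdot\frac12=\frac38$, and in that case (A1) holds.

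We choose $\rho$ uniformly and independently, and use Adleman's argument for fixing coins \cite{Adleman}. By Lemma~\ref{conic}, all $2n+5$ runs fail on a given pair $(t,m)$ with probability at most $2^{-2n-5}$. There are fewer than $2^{2n}$ pairs, so (A2) holds with probability at least $31/32$. Altogether, the probability of success is at least $\frac38\left(\frac{31}{32}\right)^2>\frac13$.
\end{proof}

\end{document}
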